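\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defini}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\newcommand{\Sh}{{\rm Sh}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\SSS}{{\mathbb S}}
\newcommand{\AAA}{{\mathbb A}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\bt}{{\bf t}}
\newcommand{\by}{{\bf y}}
\newcommand{\lto}{\longrightarrow}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\title[Supercuspidal points on Shimura varieties]{Supercuspidal points and the Shafarevich conjecture for Shimura varieties.}
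\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On d\'emontre la finitude des points entiers supercuspidaux des vari\'et\'es de Shimura, y compris celles de type exceptionnel. On en d\'eduit des cas de la conjecture de Lang pour les types $E_6$, $E_7$ et $D_n$.

\medskip

We prove that a Shimura variety, possibly of exceptional type, has finitely many integral points whose Galois representation is supercuspidal at one place. We deduce that the domains of type $E_6$, $E_7$ and $D_n$ have compact quotients with a finite, non-empty set of rational points over every extension of odd degree of a suitable number field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $L$ be a number field, $S$ a finite set of places of $L$ and $l$ a prime. Faltings' proof \cite{Fa} of the Shafarevich conjecture combines two facts about abelian varieties of a given dimension over $L$.
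\begin{enumerate}
\item The $l$-adic Tate modules of those with good reduction outside $S$ have finitely many characters.
\item Each character belongs to finitely many abelian varieties.
\end{enumerate}
Ullmo \cite{Ul} deduced the finiteness of integral points on Shimura varieties of abelian type and sufficiently small level. The conjectures of Lang and Vojta predict the same for all Shimura varieties (see \cite{UY1}). The varieties left out are those of type $E_6$, of type $E_7$, and of type $D_n$ with real factors of mixed kinds.

In \cite{UY3}, Ullmo and Yafaev attach a Galois representation to a point of any Shimura variety and generalise the Mumford-Tate, isogeny and Shafarevich conjectures to this setting. The first fact above extends easily. The second is the real difficulty, because it compares two different points. Tate and Faltings compare $A$ and $B$ by moving $A\times B$ in a larger moduli space, and no such space is available for the remaining types. The method of Lawrence and Venkatesh \cite{LV} needs a period domain much larger than the variety, whereas here the dimensions are equal. The results of \cite{ELV} and \cite{BM} show that integral points are sparse, and \cite{BST} proves analogues of some of Tate's theorems over finite fields. We know of no finiteness theorem for the rational points of a Shimura variety of type $E_6$ or $E_7$.

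In this paper we prove the second fact under a condition at a single place. Let $(G,X)$ be a Shimura datum with $G=\Res_{F/\QQ}G'$, where $G'$ is adjoint and absolutely simple. Let $\lambda\mid l$ be a place of $F$, let $G_\lambda=G'(F_\lambda)$ and let $\fg_\lambda$ be its Lie algebra. We assume throughout that
$$
G' \mbox{ has rank at least $2$ over } F_\lambda .
$$
This holds for every $\lambda$ in types $E_6$, $E_7$ and $D_n$ with $n\geq 6$, and for almost every $\lambda$ in types $D_4$ and $D_5$. Let $Y=\Sh_K(G,X)$ with $K$ neat. Let $Y_\psi$ be $Y_L$, or a twist of $Y_L$ by a finite group of Hecke automorphisms (see section 1.1). A point $x\in Y_\psi(L)$ has a representation $\rho_x\colon\Gal(\ol L/L)\to G_\lambda$. By its \emph{character} we mean its character on $\fg_\lambda$.

\begin{defini}
The point $x$ is \emph{supercuspidal} if, for some finite place $v\nmid l$ of $L$, the representation of $\Gal(\ol L_v/L_v)$ on $\fg_\lambda$ has no trivial Jordan-H\"older factor.
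\end{defini}

The name comes from the local Langlands correspondence. The condition depends only on the character. No good reduction of the Shimura variety at $v$ is required.

\begin{teo}\label{A}
\begin{enumerate}
\item Only finitely many supercuspidal points of $Y_\psi(L)$ have a given character.
\item Only finitely many $S$-integral points of $Y_\psi(L)$ are supercuspidal.
\end{enumerate}
\end{teo}

On a suitable twist every rational point is supercuspidal, and this remains true after any extension of odd degree. We obtain cases of Lang's conjecture in which no condition is imposed on the points.

\begin{teo}\label{B}
Let $D$ be a product of irreducible bounded symmetric domains which are all of type $E_6$, all of type $E_7$, or all of type $D_n$ for some $n\geq4$. There exist a number field $L$ and a smooth projective variety $V$ over $L$ such that
\begin{enumerate}
\item $V(\CC)$ is the quotient of $D$ by an irreducible torsion-free arithmetic lattice;
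\item $V(L')$ is finite and non-empty for every extension $L'/L$ of odd degree.
\end{enumerate}
\end{teo}

The points of odd degree are Zariski dense in $V$ and include Hodge generic points (remark \ref{generic}). So the theorem cannot be reduced to special subvarieties of abelian type.

Both results come from a rigidity property of the tower $\pi\colon\wt Y\to Y$ obtained by shrinking the level at $\lambda$. Over a $p$-adic field with $p\neq l$, this tower splits above small discs. We call a lift of such a disc to $\wt Y$ a \emph{plaque}.

\begin{teo}\label{C}
Let $k$ be a finite extension of $\QQ_p$ containing the reflex field $E$, with $p\neq l$, and let $\wt y_0\in\wt Y(k)$. There is a plaque around $\wt y_0$ with the following property. For every number field $L$ with $E\subset L\subset k$ and every $\rho\colon\Gal(\ol L/L)\to K_\lambda$, the number of $k$-points $\wt x$ of the plaque which are algebraic and satisfy
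\begin{equation}\label{same}
\sigma(\wt x)=\wt x\rho(\sigma)\quad\mbox{for all }\sigma\in\Gal(\ol L/L)
\end{equation}
is bounded in terms of $(G,X)$.
\end{teo}

Our results fall short of the conjectures. We do not prove the generalised Mumford-Tate conjecture of \cite{UY3}, nor the finiteness of all integral points. The local hypothesis provides a point of $\wt Y(k)$ and makes a certain centraliser finite. At an unramified place this centraliser contains a torus, and our argument gives nothing.

The idea that a local centraliser controls the points of a disc with a given Galois representation is that of \cite{LV}. There it rests on $p$-adic Hodge theory. An $l$-adic representation is constant on a $p$-adic disc, so theorem \ref{C} has to be a global statement. It is close in spirit to the step in Xie and Yang's proof of Faltings' theorem \cite{XY} which lifts a Galois equivariant homomorphism between special fibres. They use equidistribution of torsion points. We use Schneider's method in transcendence theory, applied to Hecke orbits.

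\subsection{Notations and conventions.}

We regard $\ol\QQ$ as a subfield of $\CC$ and write $\Gal_L$ for the absolute Galois group of a field $L$. When a $p$-adic field $k\supset E$ is given, we fix an $E$-embedding of $\ol\QQ$ in $\ol k$. We normalise $|p|=1/p$.

We let $n=\dim X$ and denote the compact dual of $X$ by $\check X$. The neat compact open subgroup $K$ of $G(\AAA_f)$ is a product $K_\lambda K^\lambda$ with $K_\lambda\subset G_\lambda$. All Shimura varieties are taken with their canonical models. We put
$$
\wt Y=\Sh(G,X)/K^\lambda .
$$
The group $G_\lambda$ acts on $\wt Y$ on the right, over $E$, and $\pi\colon \wt Y\to Y$ is a pro-\'etale $K_\lambda$-torsor.

Let $K'$ be a compact open subgroup of $G(\AAA_f)$ in which $K$ is normal, let $L\supset E$ and let $\psi\colon\Gal_L\to K'/K$ be a continuous homomorphism. The twist $Y_\psi$ is the form of $Y_L$ whose $L$-points are the $x\in Y(\ol\QQ)$ with $\sigma(x)=x\psi(\sigma)$ for all $\sigma$. If $\hat x\in\Sh(G,X)$ lies above such a point, there is a unique homomorphism $\hat\rho\colon\Gal_L\to K'$ lifting $\psi$ with $\sigma(\hat x)=\hat x\hat\rho(\sigma)$. Its component at $\lambda$ is $\rho_x$. Changing $\hat x$ conjugates $\rho_x$ by an arbitrary element of $K_\lambda$. For trivial $\psi$ this is the construction of \cite{UY3}.

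Integral points are taken on any fixed model of finite type over the $S$-integers. If $Y$ is projective, all rational points are integral on a projective model.

\subsection{Contents of the paper.}

In section 2 we show that $G_\lambda$ acts equicontinuously on the plaques of $\wt Y(k)$. This produces a cocompact lattice of $G_\lambda$ acting on a $p$-adic open set, without any integral model. In section 3 we bound the dimension of the Zariski closure of the diagonal Hecke orbit of several points satisfying (\ref{same}), and we deduce theorem \ref{C}. Theorem \ref{A} is proved in section 4 and theorem \ref{B} in section 5.

\section{Hecke action over a $p$-adic field.}

In this section $k$ is a finite extension of $\QQ_p$ containing $E$, with $p\neq l$. We attach a lattice in $G_\lambda$ to each point of $\wt Y(k)$.

\subsection{Plaques.}

Fix a smooth projective compactification $\ol Y$ of $Y$ whose boundary has simple normal crossings. Let $\omega$ be the canonical bundle of $Y$. For a suitable $m$, a basis $\eta_0,\eta_1,\dots$ of $H^0(Y,\omega^m)$ over $E$ embeds $Y$ in a projective space, and the closure is the Baily-Borel compactification. The $\eta_i$ have logarithmic poles on $\ol Y$ (see \cite{Mu}; the Koecher principle applies since $G'$ is not of type $A_1$).

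\begin{lem}\label{compact}
The set $\wt Y(k)$ is compact for the projective limit topology.
\end{lem}
\begin{proof}
Let $\ol Y_j$ be the normalisations of $\ol Y$ in the finite levels of $\wt Y$. The set $\varprojlim\ol Y_j(k)$ is compact. It is enough to show that none of its points lies above a point $z$ of the boundary.

Suppose that one does. Enlarging $k$, we may assume that the $b\geq1$ boundary components through $z$ are defined over $k$. The local fundamental group of $Y$ at $z$ is then $\widehat\ZZ(1)^b\rtimes\Gal_k$. The residue extensions above $z$ are trivial, so this group has the same image in $K_\lambda$ as its subgroup $\widehat\ZZ(1)^b$. That image is abelian, hence is a quotient of the coinvariants of $\widehat\ZZ(1)^b$ under $\Gal_k$. It is therefore finite.

The fundamental group of a component of $Y(\CC)$ is torsion-free and embeds in $K_\lambda$. So a small loop around a boundary component is trivial. The punctured disc which it surrounds lifts to a bounded symmetric domain, and the lift extends across the puncture. The centre of the disc would then lie in $Y$, which is absurd.
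\end{proof}

For $y\in Y(k)$ and $r<1$ in $|k^\times|$, let $B(y,r)$ be the affinoid of points of $Y$ at chordal distance at most $r$ from $y$. For small $r$ it is a closed polydisc of dimension $n$. The next lemma is a case of Kisin's local constancy theorem \cite{Ki}.

\begin{lem}
There is $r_0<1$ such that, for all $y\in\pi(\wt Y(k))$, the affinoid $B(y,r_0)$ is a polydisc over which every finite level of $\wt Y$ splits completely.
\end{lem}
\begin{proof}
Choose an open normal pro-$l$ subgroup of $K_\lambda$. The corresponding finite cover splits over a small polydisc around $y$. A polydisc over $\CC_p$ has trivial Picard group, and its units are $l$-th powers. It therefore has no connected cyclic cover of degree $l$, so the whole tower splits over $\CC_p$. Each component contains a $k$-point above $y$, and so is defined over $k$. By lemma \ref{compact} the radius can be chosen independently of $y$.
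\end{proof}

For $\wt y\in\wt Y(k)$ and $r\leq r_0$, the \emph{plaque} $\wt B(\wt y,r)$ is the lift of $B(\pi(\wt y),r)$ through $\wt y$. Two plaques of the same radius are equal or disjoint.

\begin{prop}\label{equi}
There is $c\in|k^\times|$, $c<1$, such that
$$
\wt B(\wt y,cr)\,g\subset\wt B(\wt yg,r)
$$
for all $\wt y\in\wt Y(k)$, all $g\in G_\lambda$ and all $r\leq r_0$.
\end{prop}
\begin{proof}
Finitely many discs of radius $r_0$ cover $\pi(\wt Y(k))$. Identify each of them with the closed unit polydisc, with coordinates $t_1,\dots,t_n$. The restriction of $\wt y'\mapsto\pi(\wt y'g)$ to $\wt B(\wt y,r_0)$ becomes an \'etale map $f$ from the unit polydisc to $Y$. Write
$$
f^*\eta_i=f_i\,(dt_1\wedge\dots\wedge dt_n)^m .
$$

We first bound the Gauss norms $\|f_i\|$ independently of $f$. Embed $\ol Y$ in a projective space. On each standard affine chart, $\eta_i$ is a finite sum of terms of the following shape: a polynomial in the affine coordinates, multiplied by $m$ forms $d\log u_1\wedge\dots\wedge d\log u_n$ with the $u_j$ non-zero rational functions. Choose the chart in which the pull-backs of the affine coordinates have Gauss norm at most $1$. Every non-zero meromorphic function $u$ on the polydisc satisfies $\|u^{-1}\partial u/\partial t_j\|\leq1$. Hence $\|f_i\|\leq C$, with $C$ depending only on these finitely many expressions.

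Let $J$ be the Jacobian determinant of $g$ at $\wt y$, in the coordinates of the plaques through $\wt y$ and $\wt yg$. The $\eta_i$ have no common zero. So the ratio of $\max_i|f_i(\wt y)|$ to $|J|^m$ is bounded above and below by positive constants, and $|J|$ is bounded above. The same bound for $g^{-1}$ at $\wt yg$ shows that $|J|$ is bounded below. Thus $\max_i|f_i(\wt y)|\geq\epsilon C$ for a fixed $\epsilon>0$.

Take $\delta<\epsilon$ in $|k^\times|$, and an index $i$ at which the maximum is attained. On the polydisc of radius $\delta$ around $\wt y$, the ratios $f_j/f_i$ are analytic and bounded by $1$. So $f$ is $\delta^{-1}$-Lipschitz there. With $c=\delta r_0$, it maps $\wt B(\wt y,cr)$ into $B(\pi(\wt yg),r)$. As a polydisc is connected, its image under $g$ lies in a single plaque.
\end{proof}

\subsection{The lattice.}

We use the standard principal bundle (\cite{Mi}, III.4). It is a $G$-torsor $P$ on $\Sh(G,X)$ with a flat connection, both equivariant under $G(\AAA_f)$. It comes with a map $P\to\check X$ which is $G$-equivariant and $G(\AAA_f)$-invariant. All of this is defined over $E$. A \emph{developing map} is the composite of a local horizontal section with $P\to\check X$. Over $\CC$ it is a local inverse of the uniformisation, followed by an element of $G(\CC)$. Over $k$, formal horizontal sections converge on small discs.

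Fix $\wt y_0\in\wt Y(k)$. In proving theorem \ref{C} we may enlarge $k$, so we assume that $P$ has a $k$-point above $\pi(\wt y_0)$. Choose $r_1\leq cr_0$ so small that the horizontal section through this point converges on $\wt B(\wt y_0,r_1/c)$, and that its developing map $\phi$ is an open immersion there. Put $\wt B=\wt B(\wt y_0,r_1)$.

The following is a version of Tate's pigeonhole argument \cite{Ta}, which is applied to integral models in \cite{Ki2} and \cite{BST}.

\begin{prop}\label{lattice}
There exist a set $\Omega$ with $\wt B(\wt y_0,cr_1)(k)\subset\Omega\subset\wt B(k)$, a cocompact lattice $\Gamma\subset G_\lambda$ preserving $\Omega$, and a homomorphism $\theta\colon\Gamma\to G(k)$ such that
$$
\phi(\wt y\gamma^{-1})=\theta(\gamma)\phi(\wt y)\qquad(\wt y\in\Omega,\ \gamma\in\Gamma).
$$
\end{prop}
\begin{proof}
Call $\wt y,\wt y'\in\wt Y(k)$ equivalent if, for every $g\in G_\lambda$, the points $\wt yg$ and $\wt y'g$ lie in a common plaque of radius $r_1$. This is an equivalence relation preserved by $G_\lambda$. By proposition \ref{equi}, the class of $\wt y$ contains $\wt B(\wt y,cr_1)(k)$. By lemma \ref{compact}, $K_\lambda$ has finitely many orbits on the set of classes.

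Let $\Omega$ be the class of $\wt y_0$ and $\Gamma$ its stabiliser. Then $\Gamma\backslash G_\lambda/K_\lambda$ is finite. Moreover $\Gamma\cap K_\lambda$ is trivial, because $\pi$ is injective on $\Omega$. So $\Gamma$ is a cocompact lattice.

An element of $\Gamma$ maps $\wt B$ into $\wt B(\wt y_0,r_1/c)$. It pulls our horizontal section back to another horizontal section over $\wt B$. The two differ by a constant element of $G(k)$, and this defines $\theta$.
\end{proof}

Let $U$ be the closure of $\theta(\Gamma)$ in $G(k)$. Let $H$ be the identity component of the Zariski closure of $\theta(\Gamma)$ in $G_k$. As $G_\lambda$ has rank at least $2$, we have the following facts. The first follows from Kazhdan's property (T). The others follow from Margulis' superrigidity and arithmeticity theorems (\cite{Ma}, chapters VII to IX).
\begin{enumerate}
\item The group $\Gamma$ is finitely generated, and its subgroups of finite index have finite abelianisation.
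\item The group $U$ is compact, since $p\neq l$.
\item The group $H$ is semi-simple, and each simple factor of $H_{\ol k}$ has the Dynkin type of $G'$.
\end{enumerate}
By (1), the $\QQ_p$-Lie algebra $\fu$ of $U$ is perfect. Its $k$-span is an ideal of $\Lie(H)$. By (3), this ideal is the Lie algebra of a normal algebraic subgroup, which then contains an open subgroup of $U$. Hence
\begin{equation}\label{span}
k\cdot\fu=\Lie(H).
\end{equation}

\section{Diagonal Hecke orbits.}

In this section we prove theorem \ref{C}. We keep the notations of section 2.2.

\subsection{Two $p$-adic lemmas.}

Let $e=\dim\fu$. Let $\fL\subset\fu$ be a lattice multiplied by a large power of $p$. Then the sets $U_j=\exp(p^j\fL)$ are open subgroups of $U$, normal in $U_0$. The cosets of $U_j$ in $U_0$ are the images of the cosets of $p^j\fL$ in $\fL$. Put $\Gamma_0=\theta^{-1}(U_0)$ and fix a finite symmetric set of generators of $\Gamma_0$.

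The first lemma is the Solovay-Kitaev argument, as used in \cite{GS} and \cite{Di}.

\begin{lem}\label{SK}
There is $\kappa>0$ such that, for all $j\geq2$, the elements of $\Gamma_0$ of length at most $j^\kappa$ map onto $U_0/U_j$.
\end{lem}
\begin{proof}
Let $\Delta(j)$ be the least length needed to reach all of $U_0/U_j$. As $\fu$ is perfect, $p^b\fL\subset[\fL,\fL]$ for some $b$. Every element of $[\fL,\fL]$ is a sum of $e$ brackets. The commutator of $\exp(p^jA)$ and $\exp(p^jB)$ is congruent to $\exp(p^{2j}[A,B])$ modulo $U_{3j}$. So every element of $U_{2j+b}$ is, modulo $U_{3j}$, a product of $e$ commutators of elements of $U_j$. Modulo $U_{3j}$, such a commutator depends only on its entries modulo $U_{2j}$. Therefore
$$
\Delta(3j)\leq(4e+1)\Delta(2j+b),
$$
and $\Delta$ grows at most polynomially.
\end{proof}

\begin{lem}\label{Schwarz}
Let $\Psi=\sum a_\nu z^\nu$ be a power series over $k$ in $e$ variables, with $|a_\nu|\leq p^{-|\nu|}$. Suppose that $\Psi$ has a zero in every class of $\ZZ_p^e$ modulo $p^j$. Then $|\Psi|\leq p^{-p^j}$ on $\ZZ_p^e$.
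\end{lem}
\begin{proof}
Let $\Psi_0$ be the part of degree less than $p^j$. Then $|\Psi-\Psi_0|\leq p^{-p^j}$ on $\ZZ_p^e$. Write $\Psi_0=\sum b_\nu\binom z\nu$. The supremum of $|\Psi_0|$ on $\ZZ_p^e$ is $\max|b_\nu|$. By Lucas' theorem, the binomial coefficients which occur depend, modulo $p$, only on $z$ modulo $p^j$. So $|\Psi_0|$ equals its supremum on a whole class modulo $p^j$. This class contains a zero of $\Psi$, so the supremum is at most $p^{-p^j}$.
\end{proof}

\subsection{The Zariski closure.}

Let $\wt x_1,\dots,\wt x_q\in\Omega$ be algebraic points satisfying (\ref{same}) for the same $\rho$. For $g\in G_\lambda$, put
$$
\by_g=(\pi(\wt x_1g),\dots,\pi(\wt x_qg))\in Y^q(\ol\QQ).
$$
The hypothesis on $\rho$ is used only through the relation
\begin{equation}\label{galois}
\sigma(\by_g)=\by_{\rho(\sigma)g}\qquad(\sigma\in\Gal_L).
\end{equation}
Let $\bt=(t_1,\dots,t_q)\in\check X^q(k)$, where $t_i=\phi(\wt x_i)$. Let $d$ be the dimension of the diagonal orbit $H\bt$. Let $Z\subset Y^q$ be the Zariski closure of the set of all $\by_g$.

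\begin{prop}\label{closure}
The variety $Z$ has dimension $d$. The map $\phi$ identifies one of its branches at $\by_1$ with the germ of $H\bt$ at $\bt$.
\end{prop}
\begin{proof}
We identify $\wt B^q$ with its image in $\check X^q$. Choose a local parametrisation $\Theta$ of $H\bt$ with $\Theta(0)=\bt$. Rescale it so that it maps the closed unit polydisc of dimension $d$ into $\wt B^q$. Take $\fL\simeq\ZZ_p^e$ so small that
\begin{itemize}
\item $U_0\bt\subset\Theta(pO_k^d)$;
\item $z\mapsto\exp(z)\bt$ is analytic on the polydisc of radius $p$, with values in $\wt B^q$.
\end{itemize}
Let $g_1,\dots,g_a$ represent $\Gamma_0\backslash G_\lambda/K_\lambda$.

The variety $Z$ contains the points of $\theta(\Gamma_0)\bt$, hence those of $U_0\bt$. By (\ref{span}), it contains the germ of $H\bt$. It remains to show that $\dim Z\leq d$. We suppose that $\dim Z\geq d+1$.

Embed $Y^q$ in a projective space by the Segre embedding. Let $f$ be a form of degree $N$ with coefficients in $\ZZ$. We write $|f(\by)|$ for its $p$-adic absolute value on coordinates of $\by$ of norm $1$. By proposition \ref{equi}, each $g\in G_\lambda$ maps $\wt B^q$ into a product of discs of radius $r_0<1$. On this product, one homogeneous coordinate has maximal absolute value everywhere. Dividing by it and pulling back $f$, we get an analytic function $F_g$ on $\wt B^q$. It is defined over $k$, bounded by $1$ and linear in $f$. For $\gamma\in\Gamma$ and $u\in K_\lambda$ we have
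\begin{equation}\label{transport}
|f(\by_{\gamma^{-1}gu})|=|F_g(\theta(\gamma)\bt)| .
\end{equation}
Let us say that $f$ is \emph{$R$-small} if $|f(\by_g)|\leq p^{-R}$ for all $g\in G_\lambda$. Below, the $c_i$ are positive constants independent of $N$ and $R$.

\medskip

\emph{Construction of a small form.} There are at least $c_1N^{d+1}$ monomials of degree $N$ which are linearly independent on $Z$. Consider their linear combinations with coefficients in $\{0,\dots,2^N\}$. There are at least $\exp(c_2N^{d+2})$ of them. To each we attach the coefficients of degree less than $R_0$ of the series $F_{g_i}\circ\Theta$, taken in $O_k/p^{R_0}$. These take at most $\exp(c_3R_0^{d+1})$ values. If
$$
R_0=\lfloor c_4N^{1+1/(d+1)}\rfloor
$$
with $c_4$ small, two combinations give the same values. Let $f$ be their difference. It does not vanish on $Z$, and its coefficients are at most $2^N$ in absolute value. The functions $F_{g_i}$ are bounded by $p^{-R_0}$ on $\Theta(pO_k^d)$. By (\ref{transport}), $f$ is $R_0$-small.

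\medskip

\emph{A small form has many zeros.} Let $h$ be the absolute logarithmic height. For fixed $g$, the difference $h(\pi(\wt yg))-h(\pi(\wt y))$ is bounded on $\wt Y(\ol\QQ)$. Indeed, both terms are Weil heights for the same line bundle, the extension of $\omega^m$ to the Baily-Borel compactification of level $K\cap gKg^{-1}$. By induction on the length $|\gamma|$, we get
$$
h(\by_{\gamma g_i})\leq c_5(|\gamma|+1)\qquad(\gamma\in\Gamma_0).
$$
Suppose that $f$ is $R$-small, with $R\geq R_0$. By (\ref{galois}), $|f|\leq p^{-R}$ at every conjugate of $\by_{\gamma g_i}$ over $L$. If $f(\by_{\gamma g_i})\neq0$, the product formula gives
$$
\frac{R\log p}{[L:\QQ]}\leq c_6N(|\gamma|+1).
$$
So, for $N$ large, $f(\by_{\gamma g_i})=0$ whenever $|\gamma|\leq c_7R/N$.

\medskip

\emph{Many zeros make the form smaller.} Let $j=\lfloor(c_7R/N)^{1/\kappa}\rfloor$. By lemma \ref{SK} and (\ref{transport}), each series $F_{g_i}(\exp(z)\bt)$ has a zero in every class modulo $p^j$. Lemma \ref{Schwarz} shows that $f$ is $p^j$-small. Since $R\geq R_0$, we have $R/N\geq c_8R^{1/(d+2)}$. So if $N$ is large enough, then $p^j\geq2R$ for all $R\geq R_0$.

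By induction, $f$ is $2^iR_0$-small for every $i$. It therefore vanishes at all the $\by_g$, and hence on $Z$. This is a contradiction.
\end{proof}

\subsection{Proof of theorem \ref{C}.}

Let $\nu$ be the number of connected components of $\Aut(\check X_\CC)$. We show that at most $\nu\dim G$ algebraic points of $\Omega$ satisfy (\ref{same}). We may assume that there is at least one. Fix an embedding $\ol k\to\CC$ which is the identity on $\ol\QQ$.

We first take $q=1$. By strong approximation, the closure of $\pi(\wt xG_\lambda)$ in $Y(\CC)$ contains a connected component. Proposition \ref{closure} then shows that $H\phi(\wt x)$ is open in $\check X$, for each of our points $\wt x$. So $H_\CC$ has non-trivial image in each simple factor of $\Aut(\check X_\CC)^0$. These factors have the Dynkin type of $G'$, as do those of $H_\CC$. Hence $H_\CC$ maps onto each of them. It follows that the centraliser $C$ of $H_\CC$ in $\Aut(\check X_\CC)$ meets the identity component trivially. Thus $|C|\leq\nu$.

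Suppose now that there are more than $\nu\dim G$ points. We can choose $q=\dim G+1$ of them so that $t_1,\dots,t_q$ lie in distinct orbits of $C$. Let $Z_0$ be the irreducible component of $Z$ which carries the branch given by proposition \ref{closure}. The description of this branch is an identity of formal germs, so it remains valid over $\CC$. There, the germ of $\phi$ at each $\pi(\wt x_i)$ differs from a local inverse of the uniformisation by an element of $G(\CC)$. Hence an analytic component of the preimage of $Z_0$ in $X^q$ is algebraic.

By the main theorem of \cite{UY2}, an algebraic subvariety with this property is weakly special. So this component is an orbit $M(\RR)^+(s_1,\dots,s_q)$, where $M$ is a connected semi-simple $\QQ$-subgroup of $G^q$ normalised by $(s_1,\dots,s_q)\colon\SSS\to G^q_\RR$. Each $Ht_i$ is open, so each projection of $M(\RR)^+$ has an open orbit on $X$. As $G$ is $\QQ$-simple, $M$ maps onto each factor $G$.

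We have $M\neq G^q$, because $d\leq\dim G<qn$. A subalgebra of a product of simple Lie algebras which maps onto every pair of factors is the whole product. By Goursat's lemma, there are therefore $i\neq j$ such that the image of $M$ in the corresponding $G\times G$ is the graph of an automorphism $\alpha$. This graph is its own normaliser, so $s_j=\alpha\circ s_i$. Consequently the projection of $H\bt$ to these two factors lies in the graph of an automorphism $\beta$ of $\check X_\CC$:
$$
\beta(ut_i)=ut_j\qquad(u\in H(\CC)).
$$
Thus $\beta$ commutes with $H$ on the open set $Ht_i$, and hence everywhere. So $\beta\in C$ and $\beta(t_i)=t_j$, contrary to our choice. This proves theorem \ref{C}, with the plaque $\wt B(\wt y_0,cr_1)$. \qed

\section{Finiteness of supercuspidal points.}

In this section we prove theorem \ref{A}. We view $G_\lambda$ as a subgroup of $\GL(\fg_\lambda)$.

\subsection{Supercuspidal representations.}

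\begin{lem}\label{finite}
Let $\rho\colon\Gal_L\to G_\lambda$ be supercuspidal at $v$. Then $\rho$ is semi-simple on $\fg_\lambda$. The group $\rho(\Gal_{L_v})$ is finite, and so is its centraliser in $G_\lambda$.
\end{lem}
\begin{proof}
A proper parabolic subgroup with Lie algebra $\mathfrak p$ acts trivially on the non-zero space $\mathfrak p/[\mathfrak p,\mathfrak p]$. So no such subgroup contains $\rho(\Gal_{L_v})$. By the theorem of Borel and Tits, the Zariski closures of $\rho(\Gal_{L_v})$ and $\rho(\Gal_L)$ have no non-trivial normal unipotent subgroup. This gives the semi-simplicity. Together with Grothendieck's monodromy theorem, it shows that inertia at $v$ has finite image.

The centraliser of $\rho(\Gal_{L_v})$ is an algebraic group with trivial Lie algebra, so it is finite. It contains a power of the image of a Frobenius element. Hence $\rho(\Gal_{L_v})$ is finite.
\end{proof}

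The proof of the next lemma uses an argument of Richardson \cite{Ri}.

\begin{lem}\label{conj}
Let $\rho_i$ be a sequence of supercuspidal representations of $\Gal_L$ with the same character and with values in a fixed compact subgroup of $G_\lambda$. Then infinitely many of the $\rho_i$ are conjugate under $K_\lambda$.
\end{lem}
\begin{proof}
The $\rho_i$ are semi-simple, hence isomorphic as linear representations. So they factor through a common compact $l$-adic Lie group, which is topologically finitely generated. Passing to a subsequence, we may assume that they converge to a representation $\rho$. This has the same character. It is therefore supercuspidal, semi-simple and isomorphic to the $\rho_i$.

The spaces of intertwining maps from $\rho$ to $\rho_i$ have the same dimension as the commutant of $\rho$, so they converge to it. Hence $\rho_i=a_i\rho a_i^{-1}$ with $a_i\to1$ in $\GL(\fg_\lambda)$. Let $\mathfrak c$ be a $G_\lambda$-stable complement of $\fg_\lambda$ in $\mathfrak{gl}(\fg_\lambda)$. An element of $\GL(\fg_\lambda)$ near $1$ is uniquely of the form $g\exp(c)$ with $g\in G_\lambda$ near $1$ and $c\in\mathfrak c$ near $0$. Write $a_i=g_i\exp(c_i)$. For all $\sigma$,
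$$
\exp(c_i)=\bigl(g_i^{-1}\rho_i(\sigma)g_i\rho(\sigma)^{-1}\bigr)\exp\bigl(\rho(\sigma)c_i\rho(\sigma)^{-1}\bigr).
$$
For large $i$, uniqueness gives $\rho_i=g_i\rho g_i^{-1}$, and $g_i\in K_\lambda$.
\end{proof}

\subsection{Points with a given character.}

We prove part (1) of theorem \ref{A}. Suppose that $x_1,x_2,\dots$ are distinct points of $Y_\psi(L)$ with the same character, supercuspidal at $v$. By lemma \ref{conj}, we may pass to a subsequence and choose lifts $\wt x_i\in\wt Y(\ol\QQ)$ which give the same representation $\rho$. The pair $(\rho,\psi)$ defines a homomorphism $\rho'\colon\Gal_L\to K'/K^\lambda$, and
$$
\sigma(\wt x_i)=\wt x_i\rho'(\sigma)
$$
for all $i$ and all $\sigma$.

By lemma \ref{finite}, $\rho'$ is trivial on $\Gal_k$ for some finite Galois extension $k$ of $L_v$. So the $\wt x_i$ lie in $\wt Y(k)$. By lemma \ref{compact}, we may assume that they converge to a point $\wt y_0$. For large $i$ we can write
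$$
\wt x_i=\wt x_i'u_i,
$$
where $\wt x_i'$ lies in the plaque through $\wt y_0$ and $u_i\in K_\lambda$ tends to $1$.

For $\sigma\in\Gal(k/L_v)$, put $b_\sigma(\wt y)=\sigma(\wt y)\rho'(\sigma)^{-1}$. This map fixes the $\wt x_i$, and hence $\wt y_0$. It therefore sends a small plaque around $\wt y_0$ into the plaque through $\wt y_0$. The point $b_\sigma(\wt x_i')$ lies above $x_i$, so it equals $\wt x_i'$ for large $i$. Then
$$
\wt x_i'u_i=b_\sigma(\wt x_i'u_i)=\wt x_i'\,\rho(\sigma)u_i\rho(\sigma)^{-1}.
$$
So $u_i$ centralises $\rho(\Gal_{L_v})$. The centraliser is finite, so $u_i=1$ for large $i$.

Every plaque around $\wt y_0$ thus contains infinitely many of the $\wt x_i$. They satisfy (\ref{same}) over the fixed field of $\ker\psi$, which is contained in $k$. This contradicts theorem \ref{C}. \qed

\subsection{Integral points.}

We prove part (2) of theorem \ref{A}. By part (1), it is enough to show that the $S$-integral points have finitely many characters. This is Faltings' argument. We may enlarge $S$.

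The $\rho_x$ are the fibres of a $G_\lambda$-local system on $Y_\psi$. We claim that, for $S$ large, it extends to the integral model. Choose a finite \'etale cover $Y_1\to Y_\psi$ on which the monodromy is pro-$l$. Enlarge $S$ so that it contains the places above $l$, the cover is finite \'etale over the $S$-integers, and $Y_1$ has a smooth compactification over them with relative normal crossings boundary.

Work over the strict henselisation at a place outside $S$, on a connected component $\mathcal Y$ of the model of $Y_1$. By the specialisation theorem (\cite{SGA}, XIII), the pro-$l$ fundamental group of the geometric generic fibre maps isomorphically onto that of $\mathcal Y$. In the pro-$l$ fundamental group of the generic fibre, the geometric subgroup and the kernel of the map to the group of $\mathcal Y$ are therefore normal subgroups with trivial intersection. So they commute. The geometric monodromy is Zariski dense in the adjoint group $G'_{F_\lambda}$, by Borel's density theorem. Hence the kernel acts trivially, which proves the claim.

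By \cite{Fa}, proof of Satz 5, there is a finite set $\Sigma$ of places outside $S$ with the following property: the character of a representation on $\fg_\lambda$ unramified outside $S$ is determined by its values at the Frobenius elements of $\Sigma$. For an integral point $x$, the value at $w\in\Sigma$ depends only on the reduction of $x$ modulo $w$. There are finitely many such reductions. \qed

\section{Rational points of odd degree.}

In this section we prove theorem \ref{B}. We construct a twist on which the monodromy at a place above $2$ maps onto a $2$-group without invariants in $\fg_\lambda$.

\subsection{The Shimura datum.}

Let $G_0$ be the split adjoint group of type $E_7$ if $D$ is of type $E_6$ or $E_7$. Let it be of type $D_{2m}$ if $D$ is of type $D_{2m-1}$ or $D_{2m}$. Let $T_0$ be a split maximal torus, of rank $r$. Let $M_0\supset T_0$ be a Levi subgroup of the type of $D$, so that $M_0=G_0$ in types $E_7$ and $D_{2m}$. Every minuscule cocharacter of the adjoint group of $M_0$ comes from a minuscule cocharacter of $G_0$. This is clear for $D_{2m-1}$, and for $E_6$ it follows from the decomposition $56=27+\ol{27}+1+1$.

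Choose a totally real field $F$, unramified at $2$, with more real places than $D$ has factors. Attach the factors of $D$ to distinct real places $\tau$. At such a place, choose a minuscule $\mu_\tau\in X_*(T_0)$ which defines the given factor for $M_0$. At the other real places put $\mu_\tau=0$.

Let $X_{\pm1},\dots,X_{\pm r}$ be Chevalley generators for the simple roots $\alpha_1,\dots,\alpha_r$. Choose $a_j\in F^\times$ with sign $(-1)^{\langle\alpha_j,\mu_\tau\rangle}$ at each $\tau$. The formulas
$$
w(X_j)=-a_jX_{-j},\qquad w(X_{-j})=-a_j^{-1}X_j
$$
define an involution $w$ which acts on $T_0$ by inversion. It is inner, because $-1$ lies in the Weyl group. Twist $(G_0,T_0)$ by $w$ along $F(i)/F$ to get $(G',T')$. Let $(G,T)$ be the restriction of scalars to $\QQ$. Then $w\in G(\QQ)$, and $T(\RR)$ is compact.

Define $s\colon\SSS\to T_\RR$ by $s(z)=(\mu_\tau(z/\ol z))_\tau$. By our choice of signs, $s(i)$ induces a Cartan involution. So the conjugacy class $X$ of $s$ gives a Shimura datum $(G,X)$. Its reflex field lies in the Galois closure $F_1$ of $F$, which is real and unramified at $2$. The group $G(\RR)$ has a compact factor, so the Shimura varieties are projective. We take for $\lambda$ a place above $5$, where $G'$ is split.

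\subsection{The twist.}

Let $\hat z=[s,1]\in\Sh(G,X)$ and $N=T(\AAA_f)\rtimes\langle w\rangle$. By the reciprocity law, $\Gal_{F_1(i)}$ moves $\hat z$ by elements of $T(\AAA_f)$. As the reflex field is real, complex conjugation sends $[s,g]$ to $[\ol s,g]$, where $\ol s(z)=s(\ol z)$ (\cite{Mi}, II.7). Since $\ol s=ws$, it sends $\hat z$ to $\hat zw$. The stabiliser of $\hat z$ in $N$ is the discrete normal subgroup $T(\QQ)$. So the Galois action on $\hat z$ is given by a continuous homomorphism
$$
\chi\colon\Gal_{F_1}\lto N/T(\QQ).
$$

Fix a place of $\ol\QQ$ above $2$. As $F_1$ is unramified at $2$, its decomposition group in $\Gal_{F_1}$ contains an element $\sigma_0$ with $\sigma_0(i)=-i$. Let $w_0\in T(\AAA_f)w$ represent $\chi(\sigma_0)$. It is an involution, and it acts on $T(\AAA_f)$ by inversion. Put
$$
A=T(\QQ)[2]\simeq(\ZZ/2\ZZ)^r,\qquad\Phi=A\times\langle w_0\rangle .
$$
No root is divisible by $2$ in the root lattice. So the invariants of $A$ in $\fg_\lambda$ form the Lie algebra of $T'$, on which $w_0$ acts by $-1$. Hence $\Phi$ has no non-zero invariants in $\fg_\lambda$. If $\Lambda\subset\fg_\lambda$ is a $\Phi$-stable lattice, then $\Lambda/\lambda\Lambda$ has no trivial Jordan-H\"older factor, because $\lambda$ is odd.

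Choose a neat $K=K_\lambda K^\lambda$ normalised by $\Phi$, such that $K_\lambda$ preserves $\Lambda$ and acts trivially on $\Lambda/\lambda\Lambda$. Put $K'=K\Phi$, so that $K'/K=\Phi$. Let $K_T=K\cap T(\AAA_f)$. By neatness, $K_T\langle w_0\rangle$ embeds in $N/T(\QQ)$ as an open subgroup. Let $L$ be the fixed field of its preimage under $\chi$. We get
$$
\rho_0\colon\Gal_L\lto K_T\langle w_0\rangle,\qquad\sigma(\hat z)=\hat z\rho_0(\sigma).
$$
Let $v$ be the chosen place of $L$ above $2$. Then $\sigma_0\in\Gal_{L_v}$, so $i\notin L_v$.

Replace $L$ by an extension with a place of odd local degree at least $r$ above $v$, and call this place $v$ again. We still have $i\notin L_v$. The field $L_v$ now has at least $r+2$ independent quadratic characters, and each of them comes from $L$. So there is a homomorphism $\psi_0\colon\Gal_L\to A$ such that
$$
\psi=\rho_0\psi_0\bmod K
$$
maps $\Gal_{L_v}$ onto $\Phi$. The group $A$ fixes $\hat z$, so $\sigma(\hat z)=\hat z\rho_0(\sigma)\psi_0(\sigma)$. Hence the image $z$ of $\hat z$ in $Y$ is an $L$-point of $Y_\psi$.

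\begin{prop}\label{odd}
If $L'/L$ has odd degree, then $Y_\psi(L')$ is finite.
\end{prop}
\begin{proof}
Some place $v'\mid v$ of $L'$ has odd local degree. The group $\psi(\Gal_{L'_{v'}})$ has odd index in the $2$-group $\Phi$, so it equals $\Phi$. For every $x\in Y_\psi(L')$, the representation $\rho_x$ acts on $\Lambda/\lambda\Lambda$ through $\psi$. So $x$ is supercuspidal at $v'$. As $Y$ is projective, theorem \ref{A} applies to all these points.
\end{proof}

\subsection{Proof of theorem \ref{B}.}

The involution $w$ normalises $M_0$. So $M_0$ gives a subgroup $M\supset T$ of $G$, and $M(\RR)^+s\simeq D$. Let $V$ be the normalisation of the image of $M(\RR)^+s\times\{1\}$ in $Y$. It is a smooth projective variety, the quotient of $D$ by an irreducible torsion-free arithmetic lattice.

Choose $t\in T(\QQ)$ with connected centraliser $M$. The germ of $M(\RR)^+s$ at $\hat z$ is the germ of the fixed locus of the Hecke operator $t$. For $\sigma\in\Gal_L$, the map
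$$
\hat y\longmapsto\sigma(\hat y)\bigl(\rho_0(\sigma)\psi_0(\sigma)\bigr)^{-1}
$$
fixes $\hat z$ and conjugates $t$ to $t^{\pm1}$. It therefore preserves this germ. So $V$ descends to $L$, with a finite map to $Y_\psi$, and the branch at $z$ defines an $L$-point of $V$. Proposition \ref{odd} completes the proof. \qed

\begin{rem}\label{generic}
Take a smooth curve in $V$ through its rational point, cut out by sufficiently ample divisors over $L$. Its fundamental group maps onto that of $V$, and it has a map of odd degree to $\mathbb P^1$. Serre's form of Hilbert's irreducibility theorem (\cite{Se}, 10.6) gives infinitely many points of odd degree on the curve whose Galois image contains the geometric monodromy of $V$. An open subgroup of the Galois image lies in the Mumford-Tate group (\cite{UY3}, section 2), so these points are Hodge generic in $V$. As the curve varies, they are Zariski dense.
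\end{rem}

\begin{thebibliography}{99}

\bibitem{BST} B. Bakker, A. Shankar, J. Tsimerman, \emph{Integral canonical models of exceptional Shimura varieties.} Preprint, 2024.

\bibitem{BM} Y. Brunebarbe, M. Maculan, \emph{Counting integral points of bounded height on varieties with large fundamental group.} J. reine angew. Math. 807 (2024).

\bibitem{Di} O. Dinai, \emph{Poly-log diameter bounds for some families of finite groups.} Proc. Amer. Math. Soc. 134 (2006).

\bibitem{ELV} J. Ellenberg, B. Lawrence, A. Venkatesh, \emph{Sparsity of integral points on moduli spaces of varieties.} Int. Math. Res. Not. (2023).

\bibitem{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern.} Invent. Math. 73 (1983).

\bibitem{GS} A. Gamburd, M. Shahshahani, \emph{Uniform diameter bounds for some families of Cayley graphs.} Int. Math. Res. Not. (2004).

\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1).} Lecture Notes in Math. 224, Springer, 1971.

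\bibitem{Ki} M. Kisin, \emph{Local constancy in $p$-adic families of Galois representations.} Math. Z. 230 (1999).

\bibitem{Ki2} M. Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type.} J. Amer. Math. Soc. 30 (2017).

\bibitem{LV} B. Lawrence, A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings.} Invent. Math. 221 (2020).

\bibitem{Ma} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups.} Springer, 1991.

\bibitem{Mi} J. Milne, \emph{Canonical models of (mixed) Shimura varieties and automorphic vector bundles.} In Automorphic forms, Shimura varieties, and $L$-functions, vol. I, Academic Press, 1990.

\bibitem{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case.} Invent. Math. 42 (1977).

\bibitem{Ri} R. Richardson, \emph{Conjugacy classes in Lie algebras and algebraic groups.} Ann. of Math. 86 (1967).

\bibitem{Se} J.-P. Serre, \emph{Lectures on the Mordell-Weil theorem.} Vieweg, 1989.

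\bibitem{Ta} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields.} Invent. Math. 2 (1966).

\bibitem{Ul} E. Ullmo, \emph{Points rationnels des vari\'et\'es de Shimura.} Int. Math. Res. Not. (2004).

\bibitem{UY1} E. Ullmo, A. Yafaev, \emph{Points rationnels des vari\'et\'es de Shimura: un principe du ``tout ou rien''.} Math. Ann. 348 (2010).

\bibitem{UY2} E. Ullmo, A. Yafaev, \emph{A characterization of special subvarieties.} Mathematika 57 (2011).

\bibitem{UY3} E. Ullmo, A. Yafaev, \emph{Mumford-Tate and generalised Shafarevich conjectures.} Ann. Math. Qu\'ebec 37 (2013).

\bibitem{XY} J. Xie, Z. Yang, \emph{Faltings' isogeny theorem via equidistribution.} arXiv:2609.10302.

\end{thebibliography}

\end{document}
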